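\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}

\def\Rset{{\mathbb R}}
\def\Zset{{\mathbb Z}}
\def\Tset{{\mathbb T}}
\newcommand{\Hop}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\qed}{\hfill$\square$\medskip}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Existence of local front speeds in periodic media when homogenization
fails, proved using one-way reachability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Forced mean curvature flow in a periodic medium is described by
$$
G_t+\left(F+a(x)-\dv\left(\frac{DG}{|DG|}\right)\right)|DG|=0 .
$$
In dimension $n\ge3$ it need not homogenize, even if $F+a>0$. A flat front can
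grow fingers, whose tips and bases are known to have asymptotic speeds. We
determine what happens in between. For every unit vector $p$ and all but
countably many forces $F$, the solution with $G(x,0)=p\cdot x$ satisfies
$$
\lim_{t\to\infty}\frac{p\cdot x-G(x,t)}{t}=c(x)\quad\text{for almost every }x
$$
with a periodic function $c$. This holds in every dimension, for every Lipschitz
periodic $a$, and for general motion laws with drift and strain. If $a$ is
smooth, $F+a>0$ and $n\le7$, then for almost every $F$ the function $c$ takes
finitely many values, on regions separated by smooth, strictly stable
hypersurfaces of mean curvature $F+a$. The proof resembles the combination of
one-way reachability and a minimum principle that Gao, Long, Xin and Yu
introduced for cellular flows. It also gives a generic existence theorem for the
limit value of zero-sum differential games. For general motion laws, exceptional
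forces do occur.
\end{abstract}

\noindent{\bf AMS Subject Classification:} 35B27, 35B40, 53E10, 49N70.
\medskip

\noindent{\bf Key Words:} Forced mean curvature flow, G-equation, failure of
homogenization, propagating terrace, limit value of games.

\section{Introduction}

Flames, phase boundaries and dislocation lines are pushed through heterogeneous
media by a constant force and smoothed by their curvature. Write the region
behind such a front as $\{G(\cdot,t)<0\}\subset\Rset^n$. Let $\nu$ be its outward
normal and $\kappa$ the sum of its principal curvatures, positive for a ball. We
study the motion law
$$
v_\nu=F+f(x,\nu,\kappa),
$$
where $F\in\Rset$ is the force and
\begin{equation}\label{A}
\text{$f$ is Lipschitz, $\Zset^n$-periodic in $x$, and nonincreasing in $\kappa$.}
\end{equation}
For a flat initial front with unit normal $p$, the level set formulation is
\begin{equation}\label{eq}
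G_t+\left(F+f\Big(x,\frac{DG}{|DG|},\dv\frac{DG}{|DG|}\Big)\right)|DG|=0,
\qquad G(x,0)=p\cdot x .
\end{equation}
The basic example is forced mean curvature flow,
\begin{equation}\label{mcf}
f=a(x)-\kappa .
\end{equation}
Another is the G-equation of combustion with curvature and strain,
$f=-d\kappa+V(x)\cdot\nu+d'\,\nu\cdot DV(x)\nu$. Here $d\ge0$, the flow $V$ is
periodic and $C^{1,1}$, and $F$ is the laminar flame speed.

The mean speed at $x$ up to time $t$ is the periodic function
$$
m_t(x)=m^F_t(x)=\frac{p\cdot x-G(x,t)}{t}.
$$
Homogenization in the direction $p$ means that $m_t$ tends to a constant. For
(\ref{mcf}) with $F+a>0$, Caffarelli and Monneau \cite{CM} proved this in the
plane and showed that it can fail for $n\ge3$. Gao and Kim \cite{GK} then
characterized the speeds of the fastest and the slowest part of the front, which
they call head and tail speeds. These two numbers leave the rest of the front
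undetermined.

\medskip
\noindent{\bf Question 1:} {\it When homogenization fails, does $m_t(x)$ still
converge? Does at least its average over a period cell converge?}

\medskip
\noindent The average is the burned volume per unit area and unit time, the
analogue of the bulk burning rate of \cite{CKOR}. A finer question is whether the
front splits into parts with different speeds, a possibility raised in
\cite[Section 1.1]{Fel}.

\medskip
\noindent{\bf Question 2:} {\it For positive forcing in (\ref{mcf}), are there
only finitely many speeds, and what separates them?}

\medskip
\noindent We answer both questions outside a negligible set of forces. Below,
$\Tset^n=\Rset^n/\Zset^n$, and $c^*$, $c_*$ are the upper and lower
semicontinuous envelopes of $c$.

\begin{theo}\label{main}
Let $n\ge2$, assume (\ref{A}), and fix a unit vector $p$. There is a countable set
$\mathcal N=\mathcal N(f,p)$ such that for each $F\notin\mathcal N$ there is a
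bounded periodic function $c$, continuous at almost every point, with the
following properties.
\begin{enumerate}
\item As $t\to\infty$, $m_t\to c$ uniformly on every compact set of continuity
points of $c$, and hence in $L^1(\Tset^n)$. The same holds for $-\lambda v_\lambda$
as $\lambda\to0$, where $v_\lambda$ solves the discounted problem (\ref{disc}).
\item $\max m_t\to\sup c$ and $\min m_t\to\inf c$.
\item The level sets of $c$ are stationary: $-c^*$ is a viscosity supersolution,
and $-c_*$ a viscosity subsolution, of the time-independent form of (\ref{eq}).
\end{enumerate}
Moreover, $\|m_t-c\|_{L^1(\Tset^n)}=O(t^{-1/(n+3)})$ for almost every $F$.
\end{theo}

\begin{theo}\label{finite}
Let $2\le n\le7$ and $f=a(x)-\kappa$ with $a\in C^\infty(\Tset^n)$. There is a null
set $\mathcal D\subset\Rset$, independent of $p$, with the following property. If
$F\notin\mathcal N\cup\mathcal D$ and $F+\min a>0$, then there are numbers
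$c_1>\dots>c_N>0$ and open periodic sets
$\emptyset=\Omega_0\subsetneq\Omega_1\subsetneq\dots\subsetneq\Omega_N=\Rset^n$ such that
$$
m_t\to c_i\quad\text{locally uniformly in }\Omega_i\setminus\overline\Omega_{i-1}.
$$
For $1\le i<N$:
\begin{enumerate}
\item $\partial\Omega_i$ is a smooth, embedded, strictly stable hypersurface with
$\kappa=F+a$, and $\Omega_i$ belongs to a finite family that does not depend on $p$;
\item every component of $\Omega_i$ is invariant under some $z\in\Zset^n$ with
$z\cdot p\ne0$, and contains no ball of radius larger than $(n-1)/(F+\min a)$.
\end{enumerate}
\end{theo}

Thus the fast parts of the front run along thin periodic tubes or networks of
tubes. Arbitrarily many speeds can occur on a whole interval of forces; see the
Appendix.

\begin{rmk}
For $G_\epsilon(x,t)=\epsilon G(x/\epsilon,t/\epsilon)$, Theorem \ref{main} gives
$$
G_\epsilon(x,t)-p\cdot x+t\,c(x/\epsilon)\to0\quad\text{in }L^1_{\rm loc}.
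$$
So $G_\epsilon$ converges weakly to the plane wave with speed $\int_{\Tset^n}c$,
whether or not it converges uniformly.
\end{rmk}

\begin{rmk}\label{limits}
At an exceptional force we obtain only the two-sided bound (\ref{quant}). Under
(\ref{A}) alone the set $\mathcal N$ cannot be removed, as the Appendix shows. We
do not know whether it can be removed for (\ref{mcf}). The cut-off law
$f=(1-d\kappa)_++V\cdot\nu$ of \cite{GLXY,MMTXY} satisfies (\ref{A}), but its
physical value $F=0$ might be exceptional. Our theorems concern speeds, and we do
not prove convergence to wave profiles.
\end{rmk}

The method resembles that of Gao, Long, Xin and Yu \cite{GLXY}. To control the
discounted problem in a cellular flow, they use the Kohn--Serfaty game \cite{KS}
to show that the boundary of an invariant cell can be reached from inside. They
then use a minimum principle for the inequality that reachability does not give.
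We use their minimum principle for assertion 2 of Theorem \ref{finite}. Our main
estimate has a similar division of labor, but we have no streamlines to work with. Our cells
are superlevel sets of $-\lambda v_\lambda$ itself, selected by a packing argument.
Our one-way reachability holds between two games whose forces differ by a small
$\delta>0$. The outcome is a comparison between one fixed discounted problem and
the evolution for all times (Proposition \ref{key}).

\medskip
{\bf $\bullet$ Other works.} Periodic homogenization of (\ref{mcf}) holds in every
dimension if $(F+a)^2>(n-1)|Da|$ \cite{LS}. With sign-changing forcing it can fail
even in the plane \cite{CLS}. In laminar media, generalized traveling waves with
the extreme speeds are constructed in \cite{CN,GK}. For G-equations,
homogenization fails in some cellular flows with strain \cite{XY,Cap} and in some
three-dimensional shear flows \cite{MMTXY}. To our knowledge, the limit of $m_t$
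in a general periodic medium was not known to exist, even on average, outside the
cases where it is constant. Theorem \ref{finite} is a geometric counterpart of the
propagating terraces of reaction-diffusion theory \cite{DGM,GR}. Those results use
either one space dimension or hypotheses on the periodic steady states.

Several other ingredients have precedents. Errors are offset by raising the force
in the work of Fischer and Ingmanns \cite{FI}, whose homogenization theorem for
random obstacles also holds for almost every force; see \cite{AC,Fel} for earlier
results in random media. Discarding countably many values of a monotone parameter
is familiar in control theory \cite{CK}. Playing a long game by means of a
discounted one goes back to Mertens and Neyman \cite{MN}. Lemma \ref{stable} is a
one-parameter version of White's bumpy metrics argument \cite{W}.

\medskip
{\bf $\bullet$ Outline of the paper.} Section 2 contains the viscosity framework,
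the reachability lemma and the minimum principle. Theorems \ref{main} and
\ref{finite} are proved in Sections 3 and 4. Section 5 treats differential games,
and the Appendix gives two examples.

\section{Preliminary}

We identify periodic sets and functions with sets and functions on $\Tset^n$. Fix
$\Lambda>0$ and consider forces in $[-\Lambda,\Lambda]$. Let $L\ge1$ be a Lipschitz
constant of $f$, and put $M=\Lambda+\max|f(x,\nu,0)|$. Constants $C$ depend only on
$n$, $L$ and $M$.

\subsection{Viscosity solutions and comparison}

For a symmetric matrix $A$ and $q\ne0$, put $\hat q=q/|q|$ and
$$
\Hop_F(A,q,x)=|q|\left(F+f\Big(x,\hat q,\frac{\mathrm{tr}A-\hat q\cdot A\hat q}{|q|}\Big)\right).
$$
Then (\ref{eq}) reads $G_t+\Hop_F(D^2G,DG,x)=0$. The operator is nonincreasing in
$A$, positively homogeneous of degree one in $(A,q)$, and $L|q|$-Lipschitz in $x$.
Also $|\Hop_F|\le M|q|+C\|A\|$. At $q=0$, subsolutions are defined with its lower
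semicontinuous envelope and supersolutions with its upper one. Both envelopes
vanish at $(A,q)=(0,0)$. The discounted problem is
\begin{equation}\label{disc}
\lambda v_\lambda+\Hop_F(D^2v_\lambda,p+Dv_\lambda,x)=0\quad\text{on }\Tset^n,\qquad\lambda>0 .
\end{equation}
We use the following standard facts \cite{CGG,ES,CIL,Giga,CM}.
\begin{enumerate}
\item[(V1)] The comparison principle holds for (\ref{eq}) and (\ref{disc}). Each has
a unique continuous solution, with $G-p\cdot x$ and $v_\lambda$ periodic.
\item[(V2)] Sub- and supersolutions are stable under half-relaxed limits.
\item[(V3)] If $w$ is an upper semicontinuous subsolution of
$w_t+\Hop_F(D^2w,Dw,x)=0$ in an open set, then so is $\one_{\{w\ge s\}}$. If $w$ is a
lower semicontinuous supersolution, then so is $\one_{\{w>s\}}$.
\end{enumerate}
Write
$$
c_\lambda=c^F_\lambda=-\lambda v_\lambda,\qquad u_\lambda=p\cdot x+v_\lambda .
$$
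Comparison with affine functions gives $|m_t|\le M$ and $|c_\lambda|\le M$. Finally,
the substitution
\begin{equation}\label{sym}
(G,\ v_\lambda,\ F,\ p,\ f(x,\nu,\kappa))\ \longmapsto\
(-G,\ -v_\lambda,\ -F,\ -p,\ -f(x,-\nu,-\kappa))
\end{equation}
preserves (\ref{A}) and changes the signs of $m_t$ and $c_\lambda$.

\subsection{One-way reachability}

In the game of \cite{KS}, as used in \cite{GLXY}, the force is a drift steered by
the minimizing player. With force $F+\delta$ he can imitate a second token that
moves with force $F$. If the tokens are at distance $\rho$, the imitation costs a
speed of order $\rho$. So he can catch up when $\rho\ll\delta$, while the slower
token cannot do the reverse. We use the game only as an illustration. The next lemma is
the analytic form of this observation, with a distance that may vary slowly.

\begin{lem}\label{touch}
Let $X,Y\subset\Rset^n\times\Rset$ be locally closed, with $(x_0,t_0)\in X$ and
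$(y_0,t_0)\in Y$. Suppose that $\one_X$ is a subsolution with force $F+\delta$ near
$(x_0,t_0)$, and that $1-\one_Y$ is a supersolution with force $F$ near $(y_0,t_0)$.
Let $\rho$ be a smooth function such that, near $(x_0,y_0,t_0)$,
$$
|x-y|\ge\rho(y,t)\quad\text{whenever }(x,t)\in X,\ (y,t)\in Y,
$$
with equality at $(x_0,y_0,t_0)$. If $0<\rho\le1$ and $|D\rho|\le\frac12$ at
$(y_0,t_0)$, then at that point
$$
\delta\le C_1\left(\rho+|\rho_t|+\frac{|D\rho|}{\rho}+\|D^2\rho\|\right),
$$
where $C_1\ge1$ depends only on $n$, $L$ and $M$.
\end{lem}

Proof: The function
$$
\one_X(x,t)-\big(1-\one_Y(y,t)-\rho(y,t)\big)-|x-y|
$$
has a local maximum, equal to $1$, at $(x_0,y_0,t_0)$. There $x_0\ne y_0$, so
$|x-y|$ is smooth, with Hessian of size at most $C/\rho$. Put
$e=(x_0-y_0)/|x_0-y_0|$. The parabolic theorem on sums \cite[Theorem 8.3]{CIL}
gives $\tau\in\Rset$ and matrices $A\le B$, with $\|B\|\le C/\rho$, such that
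$$
\tau+\Hop_{F+\delta}(A,e,x_0)\le0\le\tau+\rho_t+\Hop_F(B+D^2\rho,\,e+D\rho,\,y_0).
$$
Since $A\le B$, we have $\Hop_{F+\delta}(A,e,x_0)\ge\delta+\Hop_F(B,e,x_0)$. By
(\ref{A}) and $|D\rho|\le\frac12$,
$$
|\Hop_F(B+D^2\rho,e+D\rho,y_0)-\Hop_F(B,e,x_0)|
\le C\big(\rho+\|D^2\rho\|+(1+\|B\|)|D\rho|\big).
$$
These three inequalities give the claim. \qed

\subsection{The minimum principle}

\begin{lem}\label{minp}
If $u_\lambda$ has a local minimum at $y$, then $c_\lambda(y)\le0$. If $\epsilon>0$
and $G+st-\epsilon/(T-t)$ has a local maximum at a point with $0<t<T$, then $s>0$.
\end{lem}

Proof: The function $u_\lambda$ solves $\Hop_F(D^2u_\lambda,Du_\lambda,x)=c_\lambda(x)$.
A constant test function gives the first claim. The test function
$-st+\epsilon/(T-t)$ gives $s\ge\epsilon/(T-t)^2$, which is the second. \qed

\section{Proof of Theorem \ref{main}}

The main step shows that, up to a small change of the force, a single discounted
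problem predicts the speed at every point for all later times.

\begin{prop}\label{key}
There are $\theta,C>0$ such that for $\delta,\lambda\in(0,1]$, $t>0$ and
$|x-y|\le\theta\delta$,
\begin{align}
m^{F+\delta}_t(x)&\ge c^F_\lambda(y)-C\Big(\frac{\lambda}{\delta^{n+1}}+\frac1{\lambda t}\Big),\label{low}\\
m^{F-\delta}_t(x)&\le c^F_\lambda(y)+C\Big(\frac{\lambda}{\delta^{n+1}}+\frac1{\lambda t}\Big).\label{up}
\end{align}
\end{prop}

Proof: By (\ref{sym}) it suffices to prove (\ref{low}). Let $G$ be the solution with
force $F+\delta$, and let $u=u_\lambda$ and $c_\lambda$ correspond to the force $F$.
Put
$$
r=\frac{\delta}{10C_1},\qquad W=\frac{C_2}{\delta},\qquad\theta=\frac{4}{10C_1},
$$
where $C_2\ge1$ is fixed in Step 4. Fix a point $y_*$. We prove (\ref{low}) with
$y=y_*$.

\medskip
{\bf Step 1 (choosing a cell).} For $j\ge0$ set
$$
s_j=c_\lambda(y_*)-j\lambda W,\qquad S_j=\{c_\lambda\ge s_j\}.
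$$
These sets are nonempty, closed, periodic and increasing. Suppose that for each
$j<J$ some $y_j\in S_{j+1}$ is at distance more than $r$ from $S_j$. Then the points
$y_j$ are $r$-separated in $\Tset^n$, so $J\le Cr^{-n}$. Hence for some
$j\le Cr^{-n}$,
\begin{equation}\label{close}
\text{every point of $S_{j+1}$ is within distance $r$ of $S_j$.}
\end{equation}
Put $s=s_{j+1}$. Then $s\ge c_\lambda(y_*)-C\lambda\delta^{-n-1}$. If $s\le-M$, then
(\ref{low}) follows from $m_t\ge-M$. So we assume $|s|\le M$.

Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on
$[1,\infty)$. Define
$$
R(\sigma)=r+3r\,\chi\Big(\frac{\sigma-s}{\lambda W}\Big),\qquad
\mathcal P=\{(x,y):\ c_\lambda(y)\ge s,\ |x-y|\le R(c_\lambda(y))\}.
$$
The allowed distance is $r$ when $c_\lambda(y)=s$, and $4r$ when $y\in S_j$. For
$\epsilon,T>0$ consider
$$
\Psi(x,y,t)=G(x,t)-u(y)+st-\frac{\epsilon}{T-t}\quad\text{on }\mathcal P\times[0,T).
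$$
Both $\Psi$ and $\mathcal P$ are invariant under $(x,y)\mapsto(x+z,y+z)$ for
$z\in\Zset^n$, and the quotient of $\mathcal P$ is compact. So $\Psi$ has a
maximizer $(x_0,y_0,t_0)$. We will show that $t_0=0$.

\medskip
{\bf Step 2 (the boundary of the cell).} We claim that every maximizer $(x,y,t)$
has $c_\lambda(y)>s$. Otherwise $c_\lambda(y)=s$ and $|x-y|\le r$. By (\ref{close})
there is $y'\in S_j$ with $|y'-y|\le r$. Then $(x,y')\in\mathcal P$, and
$$
u(y')=p\cdot y'-\frac{c_\lambda(y')}{\lambda}\le u(y)+r-W<u(y).
$$
This contradicts maximality.

\medskip
{\bf Step 3 (the interior).} We claim that every maximizer $(x,y,t)$ with $t>0$
has $|x-y|=R(c_\lambda(y))$. Otherwise, by Step 2, $(x,y)$ is an interior point of
$\mathcal P$. Then $u$ has a local minimum at $y$, and $G+st-\epsilon/(T-t)$ has a
local maximum at $(x,t)$. Lemma \ref{minp} gives $c_\lambda(y)\le0<s$, which
contradicts Step 2.

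\medskip
{\bf Step 4 (reachability).} Suppose that $t_0>0$. Let
$\tilde G=G-\epsilon/(T-t)$ and
$$
X=\{(x,t):\tilde G(x,t)\ge\tilde G(x_0,t_0)\},\qquad
Y=\{(y,t):u(y)-st\le u(y_0)-st_0\}.
$$
The function $\tilde G$ is a subsolution with force $F+\delta$. The function $u-st$
is a supersolution with force $F$ in the open set $\{c_\lambda>s\}$, which contains
$y_0$. By (V3), $\one_X$ and $1-\one_Y$ are as in Lemma \ref{touch}.

Take $(x,t)\in X$ and $(y,t)\in Y$ with $(x,y,t)$ near $(x_0,y_0,t_0)$. Then
$\Psi(x,y,t)\ge\Psi(x_0,y_0,t_0)$. If $|x-y|<R(c_\lambda(y))$, this point would be a
maximizer, and Step 3 rules that out. Hence $|x-y|\ge R(c_\lambda(y))$. Since
$(y,t)\in Y$,
$$
c_\lambda(y)=\lambda\big(p\cdot y-u(y)\big)\ge
\lambda\big(p\cdot y-u(y_0)-s(t-t_0)\big)=:\ell(y,t),
$$
with equality at $(y_0,t_0)$. Therefore $|x-y|\ge\rho(y,t):=R(\ell(y,t))$. By Step 3,
equality holds at $(x_0,y_0,t_0)$. The function $\rho$ is smooth, and
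$$
r\le\rho\le4r,\qquad|\rho_t|+|D\rho|+\|D^2\rho\|\le Cr/W,
$$
with $C$ independent of $C_2$. For large $C_2$, Lemma \ref{touch} applies and gives
$$
\delta\le4C_1r+\frac CW=\Big(\frac25+\frac{C}{C_2}\Big)\delta .
$$
We fix $C_2$ so large that this is false. Then $t_0=0$.

\medskip
{\bf Step 5.} It follows that $\max\Psi\le p\cdot x_0-u(y_0)\le1+M/\lambda$. If
$|x-y_*|\le\theta\delta=4r$, then $(x,y_*)\in\mathcal P$ because $y_*\in S_j$. Letting
$\epsilon\to0$, with $T$ arbitrary, we obtain
$$
G(x,t)+st\le u(y_*)+1+M/\lambda\le p\cdot x+2+2M/\lambda .
$$
Thus $m_t^{F+\delta}(x)\ge s-C/(\lambda t)$, and (\ref{low}) follows from Step 1. \qed

Now define, for all $F\in\Rset$,
$$
c^+_F(x)=\limsup_{\lambda\to0,\ F'\to F,\ y\to x}c^{F'}_\lambda(y),\qquad
c^-_F(x)=\liminf_{\lambda\to0,\ F'\to F,\ y\to x}c^{F'}_\lambda(y).
$$
Then $c^-_F\le c^+_F$. As functions of $(x,F)$, $c^+$ is upper and $c^-$ is lower
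semicontinuous.

\begin{lem}\label{order}
For $0<\delta<1$ we have
\begin{equation}\label{ord}
c^+_F(y)\le c^-_{F+\delta}(x)\quad\text{if }|x-y|<\theta\delta,
\end{equation}
and, for $t\ge1$,
\begin{equation}\label{quant}
c^-_{F-3\delta}(x)-\frac{C}{\sqrt{\delta^{n+1}t}}\le m^F_t(x)\le
c^+_{F+3\delta}(x)+\frac{C}{\sqrt{\delta^{n+1}t}} .
\end{equation}
As $\delta\downarrow0$, $c^\pm_{F+\delta}\to c^+_F$ and $c^\pm_{F-\delta}\to c^-_F$
pointwise.
\end{lem}

Proof: In Proposition \ref{key} let $t\to\infty$, and then take the limits that
define $c^\pm$. If $|y-x|<\theta\delta$ and $|y'-x|<\theta\delta$, this gives
\begin{equation}\label{sand}
c^+_{F-\delta}(y)\le\liminf_{t\to\infty}m^F_t(x)\le\limsup_{t\to\infty}m^F_t(x)
\le c^-_{F+\delta}(y').
\end{equation}
Applying this with $\delta/2$, at the intermediate force and the midpoint, proves
(\ref{ord}). The pointwise limits follow from (\ref{ord}) and semicontinuity in $F$.

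By (\ref{up}) with $t\to\infty$, and then (\ref{sand}),
$$
c^{F-\delta}_\lambda(x)\ge\limsup_{t\to\infty}m^{F-2\delta}_t(x)-C\lambda\delta^{-n-1}
\ge c^-_{F-3\delta}(x)-C\lambda\delta^{-n-1}.
$$
Insert this in (\ref{low}), used with the forces $F-\delta$ and $F$, and choose
$\lambda=(\delta^{n+1}/t)^{1/2}$. This gives the first inequality in (\ref{quant}).
The second is symmetric. \qed

\begin{lem}\label{stat}
For every $F$, the function $-c^+_F$ is a supersolution and $-c^-_F$ is a
subsolution of $\Hop_F(D^2w,Dw,x)=0$.
\end{lem}

Proof: By homogeneity, $w=\lambda p\cdot x-c^{F'}_\lambda$ solves
$\Hop_{F'}(D^2w,Dw,x)=\lambda c^{F'}_\lambda$. The right side tends to zero uniformly
as $\lambda\to0$. Apply (V2). \qed

{\bf Proof of Theorem \ref{main}.} Consider the countable family of monotone
functionals
$$
I(w)=\int_{\Tset^n}w,\qquad I(w)=\sup_Bw,\qquad I(w)=\inf_Bw,
$$
where $B$ ranges over open balls with rational center and radius. By (\ref{ord}),
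$I(c^+_F)\le I(c^-_{F'})$ whenever $F<F'$. So for each $I$ the open intervals
$(I(c^-_F),I(c^+_F))$ are pairwise disjoint, and only countably many are nonempty.
Let $\mathcal N$ be the set of $F$ for which one of these intervals is nonempty for
some $I$.

Fix $F\notin\mathcal N$ and put $c=c^-_F$. Then
\begin{equation}\label{env}
c^+_F=c\ \text{ a.e.},\qquad c^*=c^+_F,\qquad c_*=c=(c^+_F)_* .
\end{equation}
In particular $c$ is continuous exactly where $c^+_F=c^-_F$, hence almost
everywhere. Letting $t\to\infty$ and then $\delta\to0$ in (\ref{quant}), we get
$$
c^-_F(x)\le\liminf_{t\to\infty,\ y\to x}m_t(y)\le\limsup_{t\to\infty,\ y\to x}m_t(y)\le c^+_F(x).
$$
The same bounds hold for $c_\lambda$ by definition. This proves assertion 1. It also
proves assertion 2, since $c^+_F$ and $c^-_F$ have the same supremum and the same
infimum. Assertion 3 is Lemma \ref{stat}.

The monotone function $F\mapsto\int c^-_F$ is differentiable at almost every
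$F\notin\mathcal N$. At such a force, (\ref{ord}) and (\ref{quant}) give
$$
\|m_t-c\|_{L^1}\le\int_{\Tset^n}(c^-_{F+4\delta}-c^-_{F-3\delta})+\frac{C}{\sqrt{\delta^{n+1}t}}
=O(\delta)+\frac{C}{\sqrt{\delta^{n+1}t}} .
$$
Take $\delta=t^{-1/(n+3)}$. \qed

\section{Proof of Theorem \ref{finite}}

In this section $f=a-\kappa$ with $a$ smooth, $2\le n\le7$, and $g=F+a$. We trap each
level set of $c$ between two barriers that come from neighboring forces, and we
minimize
$$
J(E)=\Per(E)-\int_Eg,\qquad E\subset\Tset^n,
$$
between them.

Call a closed, connected, smooth, immersed hypersurface of $\Tset^n$ with a unit
normal $\nu$ {\it stationary} for $F$ if $\kappa=g$ on it. Its Jacobi operator is
$\mathcal L=-\Delta-|\mathrm{II}|^2-\partial_\nu a$, where $\mathrm{II}$ is the second
fundamental form. It is {\it stable} if the lowest eigenvalue $\mu_1$ of $\mathcal L$
is nonnegative, and {\it strictly stable} if $\mu_1>0$. We need three known results.
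\begin{enumerate}
\item[(G1)] If $n\le7$ and $E$ minimizes $J$ among perturbations compactly supported
in an open set, then $\partial E$ is a smooth embedded hypersurface there, with
$\kappa=g$. This is the regularity theory for almost minimizers of perimeter
\cite{Mag}, followed by Schauder estimates.
\item[(G2)] If $n\le7$, an embedded stable stationary hypersurface of area at most
$A_0$ satisfies $|\mathrm{II}|\le C(n,g,A_0)$ \cite{SS,ZZ}.
\item[(G3)] Take a sequence of closed connected hypersurfaces with uniformly bounded
area and uniform bounds on $\mathrm{II}$ and each of its derivatives. Then a
subsequence consists of normal graphs over a closed connected immersed hypersurface,
with graph functions tending to $0$ in $C^\infty$ \cite{Br}.
\end{enumerate}
Let $\mathcal D$ be the set of forces that admit a stationary hypersurface with
$\mu_1=0$.

\begin{lem}\label{stable}
The set $\mathcal D$ has measure zero. If $F\notin\mathcal D$, then for each $A_0$
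there are only finitely many embedded stable stationary hypersurfaces of area at
most $A_0$, and they are strictly stable.
\end{lem}

Proof: Let $\Sigma$ be stationary for $F_0$, with $\mu_1=0$. For small
$h\in C^{2,\alpha}(\Sigma)$, let $\Phi(h,F)\in C^\alpha(\Sigma)$ be the value of
$\kappa-a-F$ on the normal graph of $h$. The derivative of $\Phi$ at $(0,F_0)$ is
$(\dot h,\dot F)\mapsto\mathcal L\dot h-\dot F$. The kernel of $\mathcal L$ is spanned
by a positive function, which is not orthogonal to the constants. So the derivative
is onto and has a one-dimensional kernel. Near $(0,F_0)$ the zeros of $\Phi$ therefore
form a smooth curve $(h(\tau),F(\tau))$, whose tangent spans the kernel of $D\Phi$.

If the graph of $h(\tau)$ has $\mu_1=0$, that kernel contains a vector $(\dot h,0)$
with $\dot h\ne0$. Hence $F'(\tau)=0$. By Sard's theorem the corresponding forces form
a null set. Immersions that are $C^3$-close to $\Sigma$ are normal graphs over it
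after reparametrization. There are countably many diffeomorphism types of closed
manifolds, and each space of immersions is separable. So countably many such
neighborhoods suffice, and $\mathcal D$ is null.

Now let $F\notin\mathcal D$, so that stability implies strict stability. Suppose
there were infinitely many hypersurfaces as in the statement. By (G2), elliptic
estimates and (G3), infinitely many of them are small normal graphs over one
immersed limit. The limit is stationary and stable, so its Jacobi operator is
invertible. By the inverse function theorem the graph functions eventually vanish,
a contradiction. \qed

For the rest of the section, $F\notin\mathcal N\cup\mathcal D$ and $\min g>0$.
Comparison with a constant in (\ref{disc}) gives $c_\lambda\ge\min g$, and so
$c\ge\min g$.

\begin{lem}\label{per}
For every $s$, $\Per(\{c>s\})\le\int_{\Tset^n}g$.
\end{lem}

Proof: As in \cite{ES}, $G$ is the locally uniform limit, as $\epsilon\to0$, of the
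smooth solutions of
$$
G^\epsilon_t=\sqrt{\epsilon^2+|DG^\epsilon|^2}\,(\dv Z-g),\qquad
Z=\frac{DG^\epsilon}{\sqrt{\epsilon^2+|DG^\epsilon|^2}},\qquad G^\epsilon(x,0)=p\cdot x .
$$
The periodic function $G^\epsilon_t$ solves a linear parabolic equation without a
zeroth order term, and it is negative at $t=0$. So it stays negative, which means
that $\dv Z\le g$.

Fix $t$ and put $m=(p\cdot x-G^\epsilon)/t$. For $\epsilon\le1$,
$$
-Dm\cdot Z\ge\frac{|DG^\epsilon|-\epsilon-1}{t}\ge|Dm|-\frac3t .
$$
Let $\psi:\Rset\to[0,1]$ be smooth and nondecreasing, with bounded derivative.
Integration by parts on $\Tset^n$ gives
$$
\int|D\psi(m)|\le\int\psi(m)\,\dv Z+\frac{3\|\psi'\|_\infty}{t}
\le\int g+\frac{3\|\psi'\|_\infty}{t}.
$$
Let $\epsilon\to0$, then $t\to\infty$, and then $\psi\to\one_{(s,\infty)}$ pointwise.
The total variation is lower semicontinuous in $L^1$ at each stage. \qed

Let $\mathcal E$ be the family of open sets $E\subset\Tset^n$ with
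$\Per(E)\le2\int g$ that are smooth domains, not necessarily connected, whose boundary
components are stable and stationary for the outward normal. By Lemma \ref{stable},
$\mathcal E$ is finite. It does not depend on $p$.

\begin{lem}\label{level}
Suppose that $|\{c=s\}|=0$ and that $K=\{c>s\}$ satisfies $0<|K|<1$. Then $K$ agrees
almost everywhere with a member of $\mathcal E$.
\end{lem}

Proof: {\bf Step 1 (barriers).} For small $\delta>0$ define the closed sets
$$
P=\{c^+_{F-\delta}\ge s\},\qquad Q=\{c^-_{F+\delta}\le s\}.
$$
By Lemma \ref{order}, as $\delta\to0$ they eventually contain any given point of
$\{c^-_F>s\}$ and $\{c^+_F<s\}$, respectively. So they are nonempty, and by (\ref{env})
\begin{equation}\label{fill}
|\Tset^n\setminus(P\cup Q)|\to0\quad\text{as }\delta\to0 .
\end{equation}
Let $d_P$ and $d_Q$ be the distances to these sets. Choose $r>0$ with
$r<\theta\delta$ and $4Lr\le\delta$. By (\ref{ord}), $c\ge s$ on $\{d_P<r\}$ and
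$c\le s$ on $\{d_Q<r\}$. The intersection of these two open sets lies in the null set
$\{c=s\}$, so it is empty.

We claim that, in the sense of distributions,
\begin{equation}\label{lap}
\Delta d_P\le g-\delta/2\quad\text{in }\{0<d_P<2r\}.
\end{equation}
In this set $d_P$ is locally semiconcave. It is therefore enough to show that
$\Delta\phi(x)\le g(x)-\delta/2$ whenever a smooth $\phi$ touches $d_P$ from below at a
point $x$ of the set. Let $y\in P$ be nearest to $x$. Then $D\phi(x)=e:=(x-y)/|x-y|$.
Also $e\cdot D^2\phi(x)e\le0$, because $d_P$ is linear on the segment $[y,x]$. The
function $\phi(\cdot+x-y)-|x-y|$ is nonpositive on $P$ near $y$ and vanishes at $y$.
So it touches $1-\one_P$ from below at $y$. By Lemma \ref{stat} and (V3), $1-\one_P$ is
a supersolution with force $F-\delta$. Hence
$$
\Delta\phi(x)\le\Delta\phi(x)-e\cdot D^2\phi(x)e\le g(y)-\delta\le g(x)-\delta/2 .
$$
This proves (\ref{lap}). By (\ref{sym}), also $\Delta d_Q\le-g-\delta/2$ in
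$\{0<d_Q<2r\}$.

\medskip
{\bf Step 2 (minimization).} Let $E$ minimize $J$ among the sets that, up to null
sets, contain $\{d_P<r/2\}$ and avoid $\{d_Q<r/2\}$. The set $K$ is admissible. By
Lemma \ref{per}, a minimizer exists and $\Per(E)\le2\int g$.

We show that the constraints are not active. Put $D_\tau=\{d_P<\tau\}$ and
$\eta=(r-d_P)_+$. The function $\eta\one_{E^c}$ is supported in
$\{r/2\le d_P\le r\}$. Multiply a mollification of (\ref{lap}) by it, integrate by
parts, and remove the mollification. Since $|Dd_P|=1$ a.e.\ outside $P$, we obtain
$$
|D_r\setminus E|-\int\eta\,d|D\one_E|\le\int_{E^c}\eta\,(g-\delta/2).
$$
For almost every $\tau$, the difference $\Per(E\cup D_\tau)-\Per(E)$ is at most the
area of $\{d_P=\tau\}\setminus E$ minus $\Per(E;D_\tau)$. The coarea formula now gives
$$
\int_0^r\big(J(E\cup D_\tau)-J(E)\big)\,d\tau\le-\frac\delta2\int_{E^c}\eta .
$$
Each $E\cup D_\tau$ is admissible, so the left side is nonnegative. Hence $E$ contains
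$\{d_P<r\}$ up to a null set. The same argument for $E^c$, $Q$ and $-g$ shows that $E$
avoids $\{d_Q<r\}$.

\medskip
{\bf Step 3.} So $E$ minimizes $J$, without constraint, in a neighborhood of its
boundary. By (G1) the boundary is smooth and stationary. The second variation of $J$
is $\int_{\partial E}\varphi\,\mathcal L\varphi\ge0$, so each component is stable. Thus
$E\in\mathcal E$. By (\ref{fill}), $|E\triangle K|\to0$ as $\delta\to0$. Since
$\mathcal E$ is finite, $K=E$ almost everywhere for small $\delta$. \qed

{\bf Proof of Theorem \ref{finite}.} All but countably many $s$ satisfy
$|\{c=s\}|=0$. By Lemma \ref{level}, the monotone function $s\mapsto|\{c>s\}|$ takes
finitely many values at these $s$. So, outside a null set, $c$ takes finitely many
values $c_1>\dots>c_N\ge\min g$. For $i<N$, the set $\{c\ge c_i\}$ agrees almost
everywhere with some $\Omega_i\in\mathcal E$. This proves assertion 1.

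On the open set $\Omega_i\setminus\overline\Omega_{i-1}$ we have $c=c_i$ almost
everywhere. There $c\le c_i$ everywhere by lower semicontinuity, and $c^+_F\ge c_i$
everywhere by upper semicontinuity. By (\ref{env}), $c^+_F=c^-_F=c_i$ on this set.
Theorem \ref{main} gives the locally uniform convergence.

Let $O\subset\Rset^n$ be a component of $\Omega_i$, with $i<N$. Suppose that every
$z\in\Zset^n$ with $O+z=O$ is orthogonal to $p$. Let $O'$ be a thin tubular
enlargement of $O$ whose boundary misses $\overline\Omega_i$. Modulo those
translations, $\overline{O'}$ is compact and $u_\lambda=p\cdot x-c_\lambda/\lambda$ is
well defined on it. As $\lambda\to0$, we have $c_\lambda\le c_{i+1}+o(1)$ uniformly on
$\partial O'$, while $c_\lambda\ge c_i-o(1)$ at some point of $O$. So for small
$\lambda$ the minimum of $u_\lambda$ over $\overline{O'}$ is attained in $O'$. This
contradicts Lemma \ref{minp}, because $c_\lambda>0$.

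Finally, suppose that $O$ contains a closed ball of radius $R>(n-1)/\min g$. Slide it
until it first touches $\partial O$. At the contact point $g=\kappa\le(n-1)/R$, which
is impossible. \qed

\section{Extension to differential games}

Let
$$
H(x,q)=\max_\alpha\min_\beta\{-b(x,\alpha,\beta)\cdot q-\ell(x,\alpha,\beta)\},
$$
where the controls range over compact sets, and $b$ and $\ell$ are continuous,
periodic in $x$, and uniformly Lipschitz in $x$. Consider
$$
w_t+H(x,Dw)+F|Dw|=0,\quad w(\cdot,0)=0,\qquad\text{and}\qquad
\lambda v+H(x,Dv)+F|Dv|=0 .
$$
Their solutions $w^F$ and $v^F_\lambda$ are the finite horizon and discounted values
of a zero-sum game \cite{EvS}. In this game one player has an extra control of speed
$|F|$. The long-time limit is known to exist under controllability, nonresonance or
nonexpansiveness conditions; see \cite{Car,QR,CQ}. None of these is needed for generic
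$F$.

\begin{theo}
For all but countably many $F$, the limits of $w^F(x,t)/t$ as $t\to\infty$ and of
$\lambda v^F_\lambda(x)$ as $\lambda\to0$ exist and are equal for almost every $x$.
\end{theo}

Proof: Fix $F$. In dimension $n+1$, take $p=e_{n+1}$ and the motion law with force
$\sigma$ and
$$
f\big((x,z),(\nu,\nu')\big)=\max_\alpha\min_\beta\{-b\cdot\nu-\ell\,\nu'\}+F|\nu| .
$$
The solution of (\ref{eq}) is $z+\tilde w(x,t)$, where $\tilde w$ has the Hamiltonian
$H+F|q|+\sigma\sqrt{1+|q|^2}$. For $\sigma=0$, the solution of (\ref{disc}) is
$v^F_\lambda$. Since $\sqrt{1+|q|^2}\le1+|q|$, comparison gives
$$
\tilde w\ge w^{F+\delta}-\delta t\quad\text{for }\sigma=\delta,\qquad
\tilde w\le w^{F-\delta}+\delta t\quad\text{for }\sigma=-\delta .
$$
Apply Proposition \ref{key} at $\sigma=0$. It shows that the functions $F-w^F/t$ and
$F-\lambda v^F_\lambda$ satisfy (\ref{low}) and (\ref{up}) in the roles of $m^F_t$ and
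$c^F_\lambda$, with $n+1$ in place of $n$. The constants are uniform for bounded $F$.
The proofs of Lemma \ref{order} and of assertion 1 of Theorem \ref{main} use only these
two inequalities and boundedness. \qed

\section{Appendix}

In both examples $n=3$, $x=(x',x_3)$ and $p=e_3$.

\medskip
{\bf Example 1 (many speeds).} We use barriers of the type introduced in \cite{CM}.
Given $k$, choose $R<1/4$ and disjoint discs $B_{3R}(z_i)\subset\Tset^2$,
$1\le i\le k$. Let $a=a(x')\ge1$ be smooth, with $a=1$ outside the discs $B_R(z_i)$,
$a\le A_i$ on $B_R(z_i)$, and $a=A_i$ on $B_{R/2}(z_i)$. Here $A_1$ is large and
$A_{i+1}=4A_i$. Let $F\in[0,1]$ and $\rho_i=|x'-z_i|$.

Put $\Phi(\rho)=-\log(1-4\rho^2/R^2)$. The level sets of $x_3+\Phi(\rho_i)$ have mean
curvature bounded in terms of $R$. So for large $A_1$ the function
$x_3+\Phi(\rho_i)-A_it/2$ is a supersolution in $\{\rho_i<R/2\}$. It tends to $+\infty$
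at the boundary, and hence $\liminf m_t\ge A_i/2$ in this cylinder.

Next let $\Theta\le0$ be smooth and nondecreasing on $(R,\infty)$, equal to
$\log(\rho-R)$ near $R$ and to $0$ for $\rho\ge2R$. On the annulus $R<\rho_j<2R$, the
operator $\Hop_F$ applied to $x_3+\Theta(\rho_j)$ is at most
$$
2\sqrt{1+\Theta'^2}-\frac{\Theta'}{\rho_j}-\frac{\Theta''}{1+\Theta'^2}.
$$
This is bounded above, because $1/\rho_j>2$. So for large $A_1$ the function
$x_3+\sum_{j>i}\Theta(\rho_j)-(A_i+1)t$ is a subsolution outside the cylinders
$\{\rho_j\le R\}$, $j>i$. It tends to $-\infty$ at their boundaries, and hence
$\limsup m_t\le A_i+1$ in $\{\rho_i<R/2\}$.

The intervals $[A_i/2,A_i+1]$ are disjoint. Thus $N\ge k$ in Theorem \ref{finite} for
almost every $F\in[0,1]$.

\medskip
{\bf Example 2 (an exceptional force).} In Bowen's example of an attracting
heteroclinic cycle \cite{Tak}, a smooth planar vector field $b$ and a smooth function
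$\ell$ have the following property. For an open set of starting points, the orbit of
$b$ stays in a fixed disc and the time averages of $\ell$ along it do not converge.
Rescale, cut off outside a slightly larger disc, and extend periodically. Take
$f=V\cdot\nu$ with $V=(-b,\ell)$, and $F=0$. Then
$$
m_t(x)=\frac1t\int_0^t\ell(X_\tau(x'))\,d\tau,
$$
where $X_\tau$ is the flow of $b$. So $m_t$ diverges on an open set, and
$0\in\mathcal N$.

\end{document}
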